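\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sB}{\mathsf B}
\newcommand{\sX}{\mathsf X}
\newcommand{\sfs}{\mathsf s}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\tg}{\mathrm{tan}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Step}[2]{\smallskip\noindent\emph{Step #1 (#2).}}
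\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title[Scalar turbulence in Euler flows]{Optimal scalar regularity and anomalous dissipation at every diffusivity for Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\in\{2,3\}$, $\beta<1/3$ and $2\alpha+\beta<1$. We construct weak solutions $u\in C^\beta_{x,t}$ of the unforced incompressible Euler equations on $\T^d$ for which the advection-diffusion equation maps $L^\infty$ into $C^\alpha$ with norm at most $C(t-s)^{-1/2}$, for all diffusivities $\kappa\in(0,1]$ and all initial times $s$. This gives Obukhov--Corrsin regularity, Richardson dispersion, and anomalous dissipation of every nonconstant $L^2$ datum, with no passage to a subsequence. The scalars converge as $\kappa\to0$, and the dissipation measure has the same support as the gradient of the limit. These solutions approximate, in $C^\beta$, every Euler solution with a larger H\"older exponent.
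\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$ and $\T^d=\R^d/\mathbb Z^d$. We study the passive scalar equation
\begin{equation}\label{e:ad}
\partial_t\rho_\kappa+u\cdot\nabla\rho_\kappa=\kappa\Delta\rho_\kappa+f\quad\text{in }\T^d\times(s,1],\qquad \rho_\kappa(\cdot,s)=\rho_\ini,
\end{equation}
when the drift is a H\"older continuous weak solution of the Euler equations
\begin{equation}\label{e:euler}
\partial_tu+\divr(u\otimes u)+\nabla p=0,\qquad \divr u=0\quad\text{in }\T^d\times[0,1].
\end{equation}
The source $f$ vanishes except in Theorem \ref{t:limit}. For $\kappa>0$ the solution of \eqref{e:ad} is unique and is classical for $t>s$. We write $P_{s,t}$ for the solution operator with $f=0$.

\subsection{Main result}

\begin{theorem}\label{t:main}
Let $0<\beta<1/3$ and $0<\alpha<\alpha'<1$, with $2\alpha+\beta<1$. Let $\bar u\in C^{\beta'}(\T^d\times[0,1])$, $\beta'>\beta$, be a weak solution of \eqref{e:euler}, for instance $\bar u=0$. There are weak solutions $u\in C^\beta(\T^d\times[0,1])$ of \eqref{e:euler}, arbitrarily close to $\bar u$ in $C^\beta$, such that the following holds for all $\kappa\in(0,1]$ and all $0\le s<t\le1$. The constants $C,c>0$ do not depend on $\kappa$, $s$, $t$ or the datum.
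\begin{enumerate}
\item[(i)] \textup{(Regularity)}
\begin{equation}\label{e:reg}
\|\rho_\kappa(t)\|_{C^\alpha}\le C(t-s)^{-1/2}\|\rho_\ini\|_{L^\infty},\qquad
\|\rho_\kappa(t)\|_{C^\alpha}\le C\|\rho_\ini\|_{C^{\alpha'}}.
\end{equation}
\item[(ii)] \textup{(Anomalous dissipation)} For every $\rho_\ini\in L^2$ with zero mean,
\[
\kappa\int_s^t\|\nabla\rho_\kappa\|_{L^2}^2\,dt'\ge c\,(t-s)^{1/\alpha}\|\rho_\ini\|_{L^2}^2.
\]
\item[(iii)] \textup{(Richardson dispersion)} If $d\sX=u(\sX,t)\,dt+\sqrt{2\kappa}\,d\sB$ starts from any point at time $s$, then $\sX_t$ has a density bounded by $C(t-s)^{-d/(2\alpha)}$. Two independent such particles satisfy $\E\operatorname{dist}(\sX_t,\sX_t')^2\ge c\,(t-s)^{1/\alpha}$.
\end{enumerate}
\end{theorem}

Both $\beta$ and $\alpha$ can be taken arbitrarily close to $1/3$. The power $1/\alpha$ is then close to Richardson's exponent $3$.

\begin{theorem}\label{t:limit}
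The solutions $u$ of Theorem \ref{t:main} can be chosen to have the following further properties. Let $s\in[0,1)$, let $\rho_\ini$ be continuous, and let $f=f(x)$ be Lipschitz. As $\kappa\to0$, the whole family $\rho_\kappa$ converges uniformly to a function $\rho$, and $\kappa|\nabla\rho_\kappa|^2$ converges weakly to a measure $\mathcal D$ on $\T^d\times(s,1)$. Moreover
\[
\supp\mathcal D=\supp\nabla_x\rho .
\]
If $f$ is not constant on any ball, then for every datum and every nonempty open set $\mathcal U\subset\T^d\times(s,1)$,
\[
\liminf_{\kappa\to0}\ \kappa\iint_{\mathcal U}|\nabla\rho_\kappa|^2\,dx\,dt>0 .
\]
\end{theorem}

In three dimensions one also obtains an $h$-principle. A smooth strict subsolution is a smooth triple with $\partial_t\bar v+\divr(\bar v\otimes\bar v+\bar R)+\nabla\bar p=0$, $\divr\bar v=0$, and $\bar R$ symmetric and positive definite. By \cite[Theorem 1.3]{BDSV}, for every $\beta'<1/3$ there are then Euler solutions $v_k\in C^{\beta'}$ with $v_k\rightharpoonup\bar v$ and $v_k\otimes v_k\rightharpoonup\bar v\otimes\bar v+\bar R$ weakly-$*$ in $L^\infty$. Taking $\bar u=v_k$ above gives the following.

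\begin{corollary}
For $d=3$, every smooth strict subsolution is the limit, in this sense, of Euler solutions that satisfy Theorems \ref{t:main} and \ref{t:limit}.
\end{corollary}

\subsection{Context}

Onsager proposed H\"older continuous Euler solutions as a description of turbulence at infinite Reynolds number. The theories of Obukhov, Corrsin and Richardson predict how such a flow acts on a scalar. Variance should be dissipated at a rate independent of $\kappa$, everywhere and at all times. The scalar should have regularity $(1-\beta)/2$, and particles should separate like $t^{1/(1-\beta)}$.

\subsubsection{Optimal regularity}
A uniform $C^\alpha$ bound with $2\alpha+\beta>1$ excludes anomalous dissipation, see \cite{DEIJ}. The range of exponents in Theorem \ref{t:main} is therefore sharp up to the endpoint.

Armstrong and Vicol \cite{AV} obtained dissipation continuous in time by iterated homogenization. Burczak, Sz\'ekelyhidi and Wu \cite{BSW1} did the same for Euler solutions in three dimensions, with no regularity bound on the scalar. In \cite{BSW2} they proved the uniform $C^\alpha$ bound for $H^{1+\alpha'}$ data and a planar drift that is not an Euler solution. These three results hold along a sequence of diffusivities, and \cite{BSW2} expresses doubt that iterated homogenization can reach all $\kappa$. That paper also poses two problems: spatial homogeneity of the dissipation (P.1), and a dense class of Euler solutions that combine homogeneous dissipation with optimal scalar regularity (P.2).

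Theorem \ref{t:main} gives such a dense class with optimal regularity, removes the subsequence, and adds regularization of rough data. Since $H^{1+\alpha'}(\T^2)\subset C^{\alpha'}$, it covers the data of \cite{BSW2}. Theorem \ref{t:limit} identifies where dissipation occurs, and proves homogeneity for a forced scalar. It also shows that vanishing diffusivity selects a unique limit, which fails for the drifts of \cite{AV,CCS}.

\subsubsection{Outlook}
We do not reach the endpoint $2\alpha+\beta=1$. Unlike \cite{BDSV,BSW1}, we do not prescribe the kinetic energy of $u$. For $f=0$, some condition on the datum is needed in (P.1), because the limit equation propagates at finite speed. Theorem \ref{t:limit} reduces that case to the assertion that for generic data $\rho$ is nowhere locally constant. We do not prove this assertion.

\subsubsection{Related works}
The other closely related results concern drifts that are not required to solve \eqref{e:euler}. Obukhov--Corrsin bounds in time-integrated norms are obtained in \cite{CCS,EL}. Hess-Childs and Rowan \cite{HCR} prove Richardson's law from a distinguished initial time, together with $L^2_tH^\sigma_x$ regularization for a non-sharp $\sigma$. For a random model of swept eddies, Fefferman and Mayboroda \cite{FM} prove Richardson's law and anomalous dissipation in expectation. De Lellis \cite{DL} proves sharp $L^2_tH^\sigma_x$ bounds in expectation for that model. See \cite{GGM} for the Kraichnan model and \cite{ABK} for self-similar random drifts.

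\subsection{Challenges and main ideas}

As in \cite{AV}, the drift is a hierarchy of alternating shears, each carried by the flow of the coarser ones. There are three difficulties.

First, a shear with stream function of size $A$ turns a diffusivity $\kappa$ into roughly $A^2/\kappa$. This map does not contract, which is the reason for the subsequences in \cite{AV,BSW1,BSW2}. We use pulses that are shorter than the diffusion time across their wavelength. A pulse of speed $U$ and duration $\tau$ then produces a diffusivity of order $U^2\tau$, for a wide range of $\kappa$. The price is that diffusion alone no longer removes the corrector. It is removed by the preceding pulse, which has randomized the relevant coordinate.

Second, the sharp exponent allows almost no loss when gradient bounds pass through a shear of large P\'eclet number. In \cite{BSW2} this is handled with correctors of very high order. We prove instead that a pulse smooths like the heat flow up to logarithms, whatever its P\'eclet number. First-order homogenization then suffices, in the spirit of the large-scale regularity theory of \cite{AL}, as was suggested in \cite{AV}.

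Third, the Reynolds stress has to be cancelled without spoiling either mechanism. We use pulses that are disjoint in time, together with a slow correction that solves the linearized Euler equations. Both ideas come from Giri and Radu \cite{GR}, whose scheme builds on Isett's gluing \cite{Isett}. We depart from \cite{GR} in two ways. The stress is cancelled by deforming the coordinates of a pulse rather than its amplitude, so each pulse is an exact shear in volume-preserving coordinates. Also, the slow correction returns every particle to its unperturbed position at the end of each period, so it does not enter the homogenized equation.

\subsection{Notations}

We write $\|\cdot\|$ for the supremum norm, and $\osc_r\phi=\sup_{|x-x'|\le r}|\phi(x)-\phi(x')|$. Functions on $\T^d$ are identified with periodic functions, and $e_k(x)=e^{ik\cdot x}$ for $k\in2\pi\mathbb Z^d$. The multiplier $\Pi_r$ has symbol $\varphi(rk)$, where $\varphi$ is smooth and radial, equals $1$ for $|k|\le1$, and vanishes for $|k|\ge2$. The Leray projection is $\bP$, and $(\divr Z)^i=\partial_jZ^{ij}$. For a diffeomorphism $X$ we put $X_*V=(\nabla X\,V)\circ X^{-1}$ and $X^*=(X^{-1})_*$. By duality,
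\[
\|\phi\|_{-1}:=\sup\Big\{\int\phi\psi:\ \|\nabla\psi\|_{L^1}\le1\Big\}=\min\{\|F\|:\ \phi=\divr F\}.
\]
Until Section \ref{s:proof}, constants in $\lesssim$ and $\approx$ are independent of the level $q$, of $\kappa$ and $s$, and of the large parameter $\lambda_*$ introduced below. At level $q$, the letter $L$ denotes a quantity $C(\log\lambda_q)^C$ with such a constant $C$. It may change from line to line.

\section{The vector field}

\subsection{Absolute parameters}

We may assume $\beta'<1/3$. Fix $\gamma\in(\beta,\beta')$ with $2\alpha+\gamma<1$. Fix $\alpha_1$ with
\begin{equation}\label{e:alpha1}
\max\{\alpha,\tfrac14\}<\alpha_1<\tfrac{1-\gamma}2,\qquad \alpha\,\tfrac{1-\gamma}{2\alpha_1}<\alpha'.
\end{equation}
Put $\theta=(1-3\gamma)/10$ and $\varsigma=(2+4\gamma)/5$. Then
\[
\varsigma-2\gamma=4\theta,\qquad1-\gamma-\varsigma=6\theta,\qquad1+\gamma-2\varsigma=2\theta,\qquad3\varsigma-1-\gamma>\tfrac15 .
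\]
We next choose $\iota>0$ small, set $b=1+\iota$, and finally choose $\lambda_*$ large. Define
\[
\lambda_q=2\pi\lceil\lambda_*^{b^q}\rceil,\quad\Lambda_q=\frac{\lambda_q}{\lambda_{q-1}},\quad U_q=\lambda_q^{-\gamma},\quad\mu_q=\lambda_q\Lambda_q^\iota,\quad\eps_q=\Lambda_q^{-2\theta},\quad\delta_q=\Lambda_q^{-\theta/4}.
\]
Let $\tau_q$ be the largest integer power of $1/(2d)$ that does not exceed $\Lambda_q^\varsigma\lambda_q^{\gamma-1}$, and set
\[
S_q=U_q\lambda_q\tau_q\approx\Lambda_q^\varsigma,\qquad T_q=2d\tau_q,\qquad\kappa_q^*=U_{q+1}^2\tau_{q+1}.
\]
Since $\Lambda_q$ is comparable to a fixed power of $\lambda_q$, any negative power of $\Lambda_q$ absorbs a factor $L$. We write $A\preceq B$ if $A\lesssim\Lambda_q^{C\iota}B$, where $C$ depends only on $d$ and $\gamma$. With this convention,
\begin{equation}\label{e:rel}
\begin{gathered}
\tau_qU_{q-1}\mu_{q-1}\preceq\Lambda_q^{-6\theta},\qquad\tau_qU_q\mu_{q-1}\preceq\Lambda_q^{-6\theta-\gamma},\qquad S_q\tau_q/\tau_{q-1}\preceq\Lambda_q^{-6\theta},\\
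\kappa_q^*/\kappa^*_{q-1}\preceq\Lambda_q^{-1-\gamma},\qquad\kappa_q^*\lambda_q^2\tau_q=S_qS_{q+1}\Lambda_{q+1}^{-1-\gamma}\preceq\Lambda_q^{-2\theta}.
\end{gathered}
\end{equation}

\subsection{Cutoffs and pulses}

At level $q\ge1$ we divide $[0,1]$ into \emph{slots} $[j\tau_q,(j+1)\tau_q]$ and \emph{cells} $[jT_q,(j+1)T_q]$. Endpoints of slots of level $q$ are endpoints of cells of level $q+1$. Slot $j$ has the \emph{normal} coordinate $n=1+(j\bmod d)$, and the other coordinates are \emph{tangential}. The normal coordinate of a slot is tangential for its neighbours.

Let $g(r)=\exp\big(-1/((r-\frac13)(\frac23-r))\big)$ on $(\frac13,\frac23)$, extended by zero, and let $g_j(t)=g(t/\tau_q-j)$. The pulse of slot $j$ is
\begin{equation}\label{e:pulse}
W_j(z,t)=U_qg_j(t)\sum_{i\text{ tangential}}c_i(\lambda_qz_n+t/\tau_q)\,\mathbf e_i,
\end{equation}
where $(c_i)=(\cos)$ if $d=2$ and $(c_i)=(\cos,\sin)$ if $d=3$. The travelling phase prevents the shear from having stationary critical lines.

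\subsection{Construction of the vector field}

A volume-preserving diffeomorphism $\Phi$ of $\T^d$, with $\Phi-\mathrm{id}$ periodic, is called \emph{flat} (at level $q$) if
\[
\|\nabla^N(\nabla\Phi-\Id)\|\lesssim_N\eps_q\mu_{q-1}^N\qquad\text{for all }N\ge0 .
\]
Inverses and compositions of flat maps are flat.

\begin{proposition}\label{p:euler}
There are divergence-free fields $u_q,v_q,w_q$, smooth in space and Lipschitz in time, such that $u=\lim u_q$ solves \eqref{e:euler} and belongs to $C^\beta_{x,t}\cap L^\infty_tC^\gamma_x$, and $\|u-\bar u\|_{C^\beta}\to0$ as $\lambda_*\to\infty$. For every $q\ge1$:
\begin{enumerate}
\item[(a)] $u_q=v_q+w_q+\divr Z_q$ and $u=u_q+\divr Z_q'$, where $Z_q,Z_q'$ are antisymmetric, $\|Z_q\|\le\lambda_q^{-10}$ and $\|Z_q'\|\le\eps_{q+1}\kappa_q^*$.
\item[(b)] $\|v_q-u_{q-1}\|\le U_q$. The flows of $v_q$ and $u_{q-1}$ over times up to $2T_q$ are flat. The two flow maps from the beginning to the end of a cell are equal.
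\item[(c)] Each slot $j$ has flat maps $\Phi_j(t)$, defined for $t$ in its cell and in the preceding slot, such that $(\partial_t+v_q\cdot\nabla)\Phi_j=0$, and $w_q=\Phi_j^*W_j$ in slot $j$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{p:euler}}

Write $\cE(u)=\bP(\partial_tu+u\cdot\nabla u)$. We construct $u_q$ and bounded matrix fields $R_q$, not necessarily symmetric, with frequencies at most $\mu_q$ and $2\mu_q$ respectively, such that
\begin{equation}\label{e:ind}
\cE(u_q)=\bP\divr R_q,\qquad\|\nabla u_q\|\le U_q\mu_q,\qquad\|R_q\|\le\Lambda_{q+1}^{-3\theta}U_{q+1}^2 .
\end{equation}
We start from $u_0=\Pi_{1/\lambda_0}\bar u$ and $R_0=u_0\otimes u_0-\Pi_{1/\lambda_0}(\bar u\otimes\bar u)$. The commutator estimate of \cite{CET} gives $\|R_0\|\lesssim\lambda_0^{-2\beta'}$, and $\|\nabla u_0\|\lesssim\lambda_0^{1-\beta'}$. So \eqref{e:ind} holds for $q=0$, because $\beta'>\gamma$ and $\iota$ is small.

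Assume \eqref{e:ind} at level $q-1$. In Steps 1--5 we work in one cell, translated to $[0,T]$. We drop the index $q$, and write $u=u_{q-1}$, $R=R_{q-1}$, $\mu=\mu_{q-1}$ and $a=\Lambda^{-3\theta}$.

\Step{1}{Classes of slow fields}
We write $F\in\cO(A)$ if $\|\nabla^NF\|\preceq A\mu^N$ for all $N\ge0$, uniformly in time. Here the implicit constant may depend on $N$, but the power of $\Lambda^\iota$ may not. Sizes multiply under products. Smooth multipliers of order zero preserve $\cO(A)$, by Schauder estimates with a H\"older exponent $\vartheta$ so small that $\mu^\vartheta\le\Lambda^\iota$. Composition with a flat map also preserves $\cO(A)$.

Let $\cV(A)=\bP\divr\cO(A)$. Equivalently, $\cV(A)$ consists of the fields $\divr Z$ with $Z\in\cO(A)$ antisymmetric. For antisymmetric $Z$ and volume-preserving $X$ we have
\begin{equation}\label{e:pot}
X_*\divr Z=\divr\big((\nabla X\,Z\,\nabla X^T)\circ X^{-1}\big),\qquad(\divr Z)\cdot\nabla V^i=\partial_j(Z^{kj}\partial_kV^i).
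\end{equation}
Thus flat maps preserve $\cV(A)$. For divergence-free fields we also have
\[
[V,V']:=V\cdot\nabla V'-V'\cdot\nabla V=\divr(V'\otimes V-V\otimes V').
\]
Let $X_t$ be the flow of $u$ from time $0$. By \eqref{e:ind}, \eqref{e:rel} and Bernstein's inequality, $R\in\cO(aU^2)$ and $\nabla u\in\cO(a^2/\tau)$. Gr\"onwall's inequality gives $\nabla X_t-\Id\in\cO(a^2)$.

\Step{2}{Frames}
Let $\eta$ be periodic and divergence-free, with $\nabla\eta\in\cO(a)$. We look for a periodic $\chi$ such that $\Phi[\eta]=\mathrm{id}+\eta+\nabla\chi$ preserves volume. The equation is
\[
\Delta\chi=-\mathcal Q(\nabla\eta+\nabla^2\chi),
\]
where $\mathcal Q$ is the sum of the principal minors of order at least two. The right side has zero mean. The contraction principle in $C^\vartheta$ gives a unique small solution $\nabla^2\chi$. After $N$ differentiations, the top-order term on the right has a small coefficient and is absorbed. Induction on $N$ gives $\nabla^2\chi\in\cO(a^2)$. The same argument for differences shows that a change $\dot\eta$ of $\eta$, with $\nabla\dot\eta\in\cO(a')$ and $a'\le a$, changes $\nabla^2\chi$ by $\cO(aa')$. Hence $\Phi[\eta]$ is flat, and the divergence-free fields $B_i[\eta]=\Phi[\eta]^*\mathbf e_i$ satisfy
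\begin{equation}\label{e:B}
B_i[\eta]=\mathbf e_i+\cO(a),\qquad B_i[\eta+\dot\eta]-B_i[\eta]=-\partial_i\dot\eta+\cO(aa').
\end{equation}
Slot $j$ will have its own time-independent $\eta_j$. Define the mean force of its pulse by
\[
\mathcal S_j=\tfrac12U^2g_j^2\sum_{i\text{ tangential}}\bP\divr\big(X_*B_i[\eta_j]\otimes X_*B_i[\eta_j]\big).
\]
Constants have zero divergence, so $\mathcal S_j\in\cV(aU^2)$.

We compute how $\mathcal S_j$ changes when $\eta_j$ changes by $\dot\eta$. Let $B=B_i[\eta_j]$, and let $\dot B\in\cO(a')$ be its change. The change of $\divr(X_*B\otimes X_*B)$ is
\[
X_*[B,\dot B]+2\divr\big((X_*B-\mathbf e_i)\otimes X_*\dot B\big)+\divr\big(X_*\dot B\otimes X_*\dot B\big).
\]
By \eqref{e:B}, $[B,\dot B]=-\partial_i^2\dot\eta+\cV(aa')$. So, with $\Delta_j$ the tangential Laplacian of slot $j$,
\begin{equation}\label{e:dS}
\dot{\mathcal S}_j=-\tfrac12U^2g_j^2\,X_*\Delta_j\dot\eta+\cV(aa'U^2).
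\end{equation}

\Step{3}{A control problem}
For a time-dependent divergence-free field $\xi$, put
\[
\mathcal F=\bP\divr R+X_*\partial_t^2\xi+2\bP\big((X_*\partial_t\xi)\cdot\nabla u\big)+\sum_{j=0}^{2d-1}\mathcal S_j .
\]
We claim that $\xi$ and $\eta_j$ can be chosen so that
\begin{equation}\label{e:control}
\xi=\partial_t\xi=0\text{ at }t=0,T,\qquad\partial_t^2\xi\in\cV(aU^2),\qquad\nabla\eta_j\in\cO(a),\qquad\mathcal F\in\cV(U^2/S).
\end{equation}
For $\xi=0$ and $\eta_j=0$ we have $\mathcal F\in\cV(aU^2)$. Suppose that $\mathcal F\in\cV(a'U^2)$ with $a'\le a$. We change $\eta_j$ by $\dot\eta_j=\eta'$ for $j<d$, and by $\dot\eta_j=\eta''$ for $j\ge d$. We change $\xi$ by the solution of
\[
\partial_t^2\dot\xi=-X^*\mathcal F+\tfrac12U^2\sum_jg_j^2\Delta_j\dot\eta_j,\qquad\dot\xi(0)=\partial_t\dot\xi(0)=0 .
\]
Let $m=\frac12U^2\int g_j^2\,dt\approx U^2\tau$. The function $g_j$ is symmetric about $(j+\frac12)\tau$, and $\sum_{j<d}\Delta_j=(d-1)\Delta$. So the conditions $\dot\xi(T)=\partial_t\dot\xi(T)=0$ read
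\begin{align*}
m(d-1)\Delta(\eta'+\eta'')&=\int_0^TX^*\mathcal F\,dt,\\
m\sum_{j<d}(j+\tfrac12)\tau\,\Delta_j(\eta'+\eta'')+md(d-1)\tau\,\Delta\eta''&=\int_0^Tt\,X^*\mathcal F\,dt .
\end{align*}
This triangular system has a divergence-free solution with $\Delta\eta',\Delta\eta''\in\cV(a')$. Hence $\nabla\dot\eta_j\in\cO(a')$ and $\partial_t^2\dot\xi\in\cV(a'U^2)$. By \eqref{e:dS}, the new value of $\mathcal F$ is
\[
2\bP\big((X_*\partial_t\dot\xi)\cdot\nabla u\big)+\cV(aa'U^2).
\]
By \eqref{e:pot} it belongs to $\cV(aa'U^2)$. After $\lceil1/(3\theta)\rceil$ repetitions we obtain \eqref{e:control}. This number does not depend on $\iota$.

\Step{4}{The slow correction}
Let $\exp\xi_t$ be the time-one flow of the autonomous field $\xi_t$. Let $v$ be the velocity field whose flow is $X_t\circ\exp\xi_t$. The formula for the derivative of the exponential map gives
\[
v=u+y,\qquad y=X_*\tilde y,\qquad\tilde y=\int_0^1(\exp r\xi)_*\partial_t\xi\,dr .
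\]
By \eqref{e:control}, $y$ vanishes at both ends of the cell, and the flows of $u$ and $v$ agree at time $T$.

Put $\varpi=a(\tau U\mu)^2$. By \eqref{e:rel}, $\varpi\preceq a^5\Lambda^{-2\gamma}\lesssim1/S$. We have $\xi\in\cO(\varpi/\mu)$. So $(\exp r\xi)_*-1$ maps $\cO(A)$ to $\cO(\varpi A)$, and by \eqref{e:pot} it maps $\cV(A)$ to $\cV(\varpi A)$. Also $y\in\cV(a\tau U^2)\subset\cO(a\tau U^2\mu)$, which gives
\[
\|y\|\le U,\qquad\nabla y\in\cO(\varpi/\tau),\qquad y\otimes y\in\cO(\varpi U^2).
\]
This proves (b). When $\partial_t$ falls on $(\exp r\xi)_*$ in $\tilde y$, it produces the bracket of two divergence-free fields in $\cO(a\tau U^2\mu)$. Such a bracket lies in $\cV(\varpi U^2)$. Hence
\[
\tilde y-\partial_t\xi\in\cV(\varpi\tau U^2),\qquad\partial_t\tilde y-\partial_t^2\xi\in\cV(\varpi U^2).
\]
Since $\partial_ty+[u,y]=X_*\partial_t\tilde y$, we have
\[
\cE(v)=\bP\divr R+X_*\partial_t\tilde y+2\bP(y\cdot\nabla u)+\bP\divr(y\otimes y).
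\]
Comparing with $\mathcal F$, we obtain
\begin{equation}\label{e:Ev}
\cE(v)+\sum_j\mathcal S_j\in\cV(U^2/S).
\end{equation}

\Step{5}{The pulses}
Let $\Phi_j(t)=\Phi[\eta_j]\circ(X_t\circ\exp\xi_t)^{-1}$. These maps are flat and are transported by $v$. We extend them to the preceding slot by the flow of $v$. In slot $j$ we put $w=\Phi_j^*W_j$. Then $w=Ug_j\sum_ic_ib_i$, where $c_i$ is evaluated at $\lambda\Phi_j^n+t/\tau$, and
\[
b_i=\Phi_j^*\mathbf e_i=X_*B_i[\eta_j]+\cO(\varpi),\qquad b_i\cdot\nabla\Phi_j^n=0 .
\]
We have
\[
\cE(v+w)=\cE(v)+\bP\big(\Phi_j^*\partial_tW_j+2w\cdot\nabla v+w\cdot\nabla w\big).
\]
The fields $W_j$ and $\partial_tW_j$ have antisymmetric potentials of size $U/\lambda$ and $U/(\lambda\tau)=U^2/S$. By \eqref{e:pot}, the first two terms in the parentheses are divergences of matrices of size $\lesssim U^2/S$.

The last term is $U^2g_j^2\sum c_ic_{i'}\,b_i\cdot\nabla b_{i'}$. Replacing $c_ic_{i'}$ by its mean $\frac12\delta_{ii'}$ and applying $\bP$ gives $\mathcal S_j+\cV(\varpi U^2)$, which combines with \eqref{e:Ev}. The remainder has zero mean. It is a sum of terms $Ve^{\pm2i\lambda\Phi^n_j}$ with $V\in\cO(U^2\mu)$. For such a term,
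\[
Ve^{\pm2i\lambda\Phi^n_j}=\divr\Big(\frac{V\otimes\nabla\Phi_j^n}{\pm2i\lambda|\nabla\Phi_j^n|^2}\,e^{\pm2i\lambda\Phi^n_j}\Big)+V'e^{\pm2i\lambda\Phi^n_j},
\]
where $V'$ is smaller than $V$ by a factor $\mu/\lambda$. We repeat this until the last amplitude is below $\lambda^{-2}$, and apply $\nabla\Delta^{-1}$ to what is left. The remainder is thus the divergence of a matrix of size $\preceq U^2/\Lambda$. Altogether, $u'=v+w$ satisfies
\[
\cE(u')=\bP\divr R',\qquad\|R'\|\preceq U^2/S,\qquad\|\nabla^Nu'\|\lesssim_NU\lambda^N\quad(N\ge1).
\]

\Step{6}{Conclusion}
Put $v_q=v$ and $w_q=w$ in each cell. With $\Pi=\Pi_{2/\mu_q}$, set
\[
u_q=\Pi u',\qquad R_q=\Pi R'+u_q\otimes u_q-\Pi(u'\otimes u').
\]
Since $\mu_q/\lambda=\Lambda^\iota$, the derivative bounds show that $1-\Pi$, applied to $u'$ or to $u'\otimes u'$, is at most $\lambda^{-20}$ in $C^1$. This gives the bound on $Z_q$. It also gives \eqref{e:ind}, because
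\[
U^2/S\approx\Lambda^{-2\gamma-4\theta}U^2\preceq\Lambda^{-\theta}\Lambda_{q+1}^{-3\theta}U_{q+1}^2 .
\]

We have $\|u_q-u_{q-1}\|\lesssim U_q$ and $\|\nabla(u_q-u_{q-1})\|\lesssim U_q\lambda_q$. The equation in \eqref{e:ind} gives $\|\partial_tu_q\|\preceq U_q\lambda_q$. So $u\in L^\infty_tC^\gamma_x$, and $\|u_q-u_{q-1}\|_{C^\beta_{x,t}}\preceq\lambda_q^{\beta-\gamma}$. The sum of these norms tends to zero as $\lambda_*\to\infty$, and so does $\|u_0-\bar u\|_{C^\beta}$. Since $R_q\to0$, the limit solves \eqref{e:euler}. Finally, the fields $y$ and $w$ of level $q+1$ have potentials of size $\preceq\Lambda_{q+1}^{-3\theta}\kappa_q^*$ and $\lesssim\kappa_q^*/S_{q+1}$. Summing over the finer levels gives the bound on $Z_q'$. \qed

\section{Analysis of a pulse}\label{s:pulse}

We fix a level $q$ and a slot $j$, drop the index $q$, and put $\ell=1/\lambda$. In this section $\kappa$ is any number with
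\begin{equation}\label{e:window}
\kappa_q^*/S_{q+1}\lesssim\kappa\lesssim\kappa_{q-1}^* .
\end{equation}
Let $\tilde W_j$ be given by \eqref{e:pulse} with $g$ replaced by $\tilde g=g+\lambda^{-10}$. Since $|g'|\lesssim g\log^2g$, we have $|\tilde g'|\lesssim\tilde g\log^2\lambda$. For $(j-\frac14)\tau\le s<t\le(j+1)\tau$, let $K_{s,t}$ be the solution operator of $\partial_t+\tilde W_j\cdot\nabla-\kappa\Delta$ on $\R^d$, with kernel $k_{s,t}(z,z')$. Let $K_j$ be the operator over the whole slot.

For $d=3$ we identify the tangential plane with $\mathbb C$. Then $K_{s,t}\phi(z)=\E\,\phi(z+\omega(z))$, where $\sB$ is a Brownian motion and
\[
\omega(z)=\sqrt{2\kappa}\,\sB_{t-s}-(e^{i\lambda z_n}\sZ_{s,t},0),\qquad
\sZ_{s,t}=\int_s^tU\tilde g_j(r)\,e^{ir/\tau+i\lambda\sqrt{2\kappa}\,\sB^n_{t-r}}\,dr .
\]
For $d=2$ one takes the real part. Let $\bar K_j$ be the convolution operator obtained from $K_j$ by drawing the phase $\lambda z_n$ in $\omega$ uniformly at random. It is the average of the conjugates of $K_j$ by normal translations. With $\sZ$ taken over the whole slot, define
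\begin{equation}\label{e:eddy}
\sfs=\kappa\lambda^2\tau,\qquad\sigma=(\kappa\tau)^{1/2},\qquad\kappa'=\kappa+\frac{d-1}{4d\tau}\,\E|\sZ|^2,\qquad D=(\kappa'\tau)^{1/2}.
\end{equation}
A direct computation gives
\begin{equation}\label{e:Z2}
\E|\sZ|^2=U^2\tau^2\int_0^1\!\!\int_0^1\tilde g(r)\tilde g(r')\cos(r-r')\,e^{-\sfs|r-r'|}\,dr\,dr'\approx\frac{U^2\tau^2}{1+\sfs}.
\end{equation}
Hence $D^2\approx\ell^2\big(\sfs+S^2/(1+\sfs)\big)$. From \eqref{e:window} and \eqref{e:rel},
\begin{equation}\label{e:scales}
\kappa\ge\lambda^{-2},\qquad\Lambda^{1/6}S^{-2}\le\sfs\lesssim S^2,\qquad\ell S^{1/2}\lesssim D\lesssim U\tau .
\end{equation}

\begin{lemma}\label{l:step}
\begin{enumerate}
\item[(a)] The maps $z\mapsto z+r\omega(z)$, $0\le r\le1$, preserve volume. The probability that $\sup_z|\omega(z)|\ge R$ is at most $Ce^{-cR^2/D^2}$. In particular
\[
\|K_{s,t}\phi-\phi\|\lesssim\osc_D\phi,\qquad\|K_{s,t}\phi-\phi\|_{-1}\lesssim D\|\phi\| .
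\]
\item[(b)] The step of $\bar K_j$ has mean zero. Its covariances over the slots of a cell add up to $2\kappa'T\,\Id$. The symbol of $\bar K_j$ has modulus at most $1-c\min\{1,D^2|k_\tg|^2\}$.
\item[(c)] $(K_j-\bar K_j)e_k$ contains only frequencies $k+m\lambda\mathbf e_n$ with integers $m\ne0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:smooth}
Let $\mathsf w=(1+|z-z'|/D)^5$. With the integral taken in either variable,
\begin{equation}\label{e:S1}
\int\big(|\nabla_zk_{s,t}|+|\nabla_{z'}k_{s,t}|\big)\,\mathsf w\le L\,(\kappa(t-s))^{-1/2}.
\end{equation}
Over the whole slot,
\begin{equation}\label{e:S2}
\|\nabla_\tg K_j\phi\|+\|\nabla_\tg\bar K_j\phi\|\le\frac{L}{\ell\Lambda^{1/12}}\,\osc_D\phi .
\end{equation}
\end{lemma}

\subsection{Proof of Lemma \ref{l:step}}

The maps in (a) are shears followed by translations. If $\sfs\le1$, then $|\sZ_{s,t}|\lesssim U\tau$. If $\sfs\ge1$, apply It\^o's formula to the integrand of $\sZ_{s,t}$. This writes $\sZ_{s,t}$ as a term of size $\lesssim U\tau/\sfs$ plus a martingale with quadratic variation $\lesssim U^2\tau^2/\sfs$. So $\sZ_{s,t}$ has Gaussian tails at scale $U\tau(1+\sfs)^{-1/2}$. This gives the tail bound and the first inequality. The second follows by duality from
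\[
\int|\psi(z+\omega(z))-\psi(z)|\,dz\le\sup|\omega|\,\|\nabla\psi\|_{L^1}.
\]

In (b), the covariance is diagonal. Its normal entry is $2\kappa\tau$, and its tangential entries are $2\kappa\tau+\frac12\E|\sZ|^2$. Each coordinate is tangential in $2(d-1)$ slots of a cell, which gives the sum. The modulus of the symbol is at most $e^{-\sigma^2|k_\tg|^2}\E|J_0(|k_\tg||\sZ|)|$, where the Bessel function satisfies $|J_0(r)|\le1-c\min\{1,r^2\}$. By \eqref{e:Z2}, the tail bound and the Paley--Zygmund inequality, $|\sZ|^2\ge\frac12\E|\sZ|^2$ with probability at least $c$. This proves (b).

Finally, $K_je_k=e_k\,\E e^{ik\cdot\omega(z)}$. The last factor is a $2\pi\ell$-periodic function of $z_n$, and its mean is the symbol of $\bar K_j$. This proves (c). \qed

\subsection{Proof of Lemma \ref{l:smooth}}

It suffices to treat $d=3$, since the planar equation is the restriction to functions independent of one tangential coordinate. Tangential diffusion commutes with the equation. So $K_{s,t}=K^0_{s,t}e^{\kappa(t-s)\Delta_\tg}$, where $K^0$ has only normal diffusion. Put $h_*=\min\{\tau/\log^2\lambda,\ \ell^2/\kappa\}$.

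\Step{1}{Short windows}
Let $t-s=h\le h_*$, and put
\[
\nu=\lambda(2\kappa h)^{1/2}\le2,\qquad\nu_0=h/\tau\le1,\qquad V=U\tilde g_j(t).
\]
We claim that, pointwise,
\begin{equation}\label{e:short}
(\kappa h)^{1/2}|\partial_nK^0_{s,t}\phi|+Vh\nu(\nu+\nu_0)\,|\nabla_\tg K^0_{s,t}\phi|\lesssim(K^0_{s,t}\phi^2)^{1/2}.
\end{equation}
Fix a point. Apply an isometry, translate the argument of $\phi$, and rescale the three coordinates by $(2\kappa h)^{1/2}$, $Vh\nu(\nu+\nu_0)$ and $Vh\nu$. The point becomes the origin, and $K^0_{s,t}\phi(y,\zeta)=\E\,\phi(F)$, where
\[
F=\Big(y+\sB_1,\ \zeta+\int_0^1\mathsf g(r)\,p(y+\sB_r,r)\,dr\Big),
\]
\[
p(y,r)=\Big(\frac{\cos(\nu y+\nu_0r)-\cos\nu_0r}{\nu(\nu+\nu_0)},\ \frac{\sin(\nu y+\nu_0r)-\sin\nu_0r}{\nu}\Big).
\]
Here $\sB$ is scalar, $\mathsf g\approx1$ and $|\mathsf g'|\lesssim1$. All $y$-derivatives of $p$ are $\lesssim1+y^2$, uniformly in $\nu$ and $\nu_0$. Hence $F$ and $\partial_yF$ have uniformly bounded Malliavin--Sobolev norms at the origin. By Lemma \ref{l:malliavin}, \eqref{e:short} follows once we have a uniform small-ball estimate for the Malliavin matrix of $F$.

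Its quadratic form at a unit vector $(\xi_0,\xi_1,\xi_2)$ is $\|H\|^2_{L^2(0,1)}$, where
\[
H(r)=\xi_0+\int_r^1\mathsf g\,\Big(-\xi_1\frac{\sin((\nu+\nu_0)Y)}{\nu+\nu_0}+\xi_2\cos((\nu+\nu_0)Y)\Big)dr',\qquad Y_r=\frac{\nu\sB_r+\nu_0r}{\nu+\nu_0}.
\]
Suppose that $\|H\|_{L^2}\le\epsilon$ and $\|\sB\|_{C^{1/4}}\le\epsilon^{-1/10}$. The second condition fails with probability $O(\epsilon^N)$ for every $N$. Interpolation gives
\[
\|H'\|\lesssim\|H\|_{L^2}^{1/7}\|H\|_{C^{5/4}}^{6/7}\lesssim\epsilon^{2/35}.
\]
Evaluating $H(1)$ and $H'(0)$ gives $|\xi_0|+|\xi_2|\lesssim\epsilon^{2/35}$. So $|\xi_1|\ge\frac12$, and by continuity of $Y$ we get $\sup|Y|\le\epsilon_1:=C\epsilon^{2/35}$.

If $\nu/(\nu+\nu_0)\le\epsilon_1^{1/2}$, this forces $|\sB_1|\gtrsim\epsilon_1^{-1/2}$. Otherwise, by Anderson's inequality, its probability is at most that of $\sup|\sB|\le\epsilon_1^{1/2}$. In both cases the probability is $\lesssim e^{-c/\epsilon_1}$. This proves \eqref{e:short}.

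\Step{2}{Long windows}
Let $\ell^2/\kappa\le t-s\le\tau/\log^2\lambda$. Use $\ell^2/\kappa$ as the unit of time, $\ell$ as the normal unit of length, and $V\ell^2/\kappa$ as the tangential unit. Call the length of the window $h$. We show that
\begin{equation}\label{e:long}
\|\partial_nK^0_{s,t}\phi\|\lesssim h^{-1/2}\log(2+h)\,\|\phi\| .
\end{equation}
By Step 1 we may assume $h\ge8$. We use two standard couplings, see \cite{Lindvall}. Let $\|\phi\|\le1$.

Let $\mathsf T$ be a tangential translation by a vector of length at most $c$. By \eqref{e:short}, the operator $P$ over a window of unit length satisfies $\|(\mathsf T-1)P\|_{L^\infty\to L^\infty}\le1$. So the minimum of the kernels of $P$ and $\mathsf TP$ has mass at least $\frac12$. Normalizing this minimum gives
\[
P=\tfrac14(1+\mathsf T^{-1})P'+\tfrac12P'',
\]
where $P'$ and $P''$ are Markov operators that commute with $\mathsf T$. We expand a product of such factors, and use that $(\mathsf T-1)\big(\frac{1+\mathsf T^{-1}}2\big)^J$ has norm $\lesssim(1+J)^{-1/2}$. It follows that $\phi_1=K^0_{s,s+h/2}\phi$ satisfies
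\[
|\phi_1(z+v)-\phi_1(z)|\lesssim h^{-1/2}(1+|v|)\qquad\text{for tangential }v .
\]

Now start two backward trajectories at time $t-1$, from points whose difference is normal and of length at most $1$. Couple their normal coordinates by reflection until they meet, after a time $\mathsf t$, and synchronously afterwards. The probability that $\mathsf t>r$ is $\lesssim r^{-1/2}$. Up to time $\mathsf t\wedge(h/2-1)$, It\^o's formula writes each tangential displacement as a bounded term plus a martingale with quadratic variation $\lesssim\mathsf t\wedge h$. By Davis's inequality, its first moment is $\lesssim1+\E(\mathsf t\wedge h)^{1/2}\lesssim\log h$. After time $\mathsf t$ the difference of the two trajectories is constant. Therefore $\phi_2=K^0_{s,t-1}\phi$ satisfies
\[
|\phi_2(z)-\phi_2(z')|\lesssim h^{-1/2}\log h\,(1+|z-z'|).
\]
Applying \eqref{e:short} on $[t-1,t]$ to $\phi_2-\phi_2(z)$ proves \eqref{e:long}.

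\Step{3}{Conclusion}
If $t-s>\tau/\log^2\lambda$, we use only the last window of that length. Steps 1 and 2, together with tangential diffusion, give
\[
\int|\nabla_zk_{s,t}|\,dz'\le L(\kappa(t-s))^{-1/2}
\]
in all cases. Next, apply \eqref{e:short} to the last window of length $\min\{t-s,h_*\}$ and use Jensen's inequality. This gives the crude bound
\[
|\nabla K_{s,t}\phi|\lesssim\lambda(\kappa(t-s))^{-1/2}(K_{s,t}\phi^2)^{1/2}.
\]
By Lemma \ref{l:step}(a), the region $|z-z'|\ge R$ therefore contributes $\lesssim\lambda(\kappa(t-s))^{-1/2}e^{-cR^2/D^2}$. Summing over dyadic $R\ge D\log\lambda$ inserts the weight $\mathsf w$.

The adjoint equation has the same form, which gives the bound for $\int|\nabla_{z'}k|\,\mathsf w\,dz$. The equation is invariant under tangential translations and under screw motions along $\mathbf e_n$. Hence the integrands depend only on $\big(e^{-i\lambda z_n}(z'_\tg-z_\tg),\,z_n'-z_n\big)$, and the integrals in $z$ and in $z'$ are equal. This proves \eqref{e:S1}.

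For \eqref{e:S2}, note that $\nabla_\tg$ commutes with the evolution. Apply \eqref{e:short} to a window of length $h_*$ in the middle of the slot, where $V\approx U$. The norm of $\nabla_\tg K_j$ on $L^\infty$ is then at most $L/(\ell S\sfs^{1/2})$ if $\sfs\le1$, and at most $L\sfs/(\ell S)$ if $\sfs\ge1$. Tangential diffusion gives the further bound $C/(\ell\sfs^{1/2})$. We have $S\sfs^{1/2}\ge\Lambda^{1/12}$ by \eqref{e:scales}, and $\max\{S/\sfs,\sfs^{1/2}\}\ge S^{1/3}\ge\Lambda^{1/12}$. The tail bound above allows us to replace $\|\phi\|$ by $L\osc_D\phi$. Averaging over translations gives the estimate for $\bar K_j$. \qed

\section{Decomposition lemmas}

The next two lemmas allow us to change frames. We keep the level $q$ fixed, and write $\eps=\eps_q$ and $\mu=\mu_{q-1}$.

\begin{lemma}\label{l:comm}
Let $\Theta$ be flat. Let $\chi_r$ be convolution with $r^{-d}\chi(\cdot/r)$, where $\chi$ belongs to a bounded set of Schwartz functions. Then $\psi=\chi_r(\phi\circ\Theta)-(\chi_r\phi)\circ\Theta$ satisfies $\|\psi\|\lesssim\eps\osc_r\phi$. If $\chi$ is even, then also $\|\psi\|_{-1}\lesssim\eps r\osc_r\phi$.
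\end{lemma}

\begin{proof}
Put $\phi'=\phi\circ\Theta$. Then $\psi(x)=\int\Gamma(x,y)\phi'(y)\,dy$, where
\[
\Gamma(x,y)=r^{-d}\Big(\chi\Big(\frac{x-y}r\Big)-\chi\Big(\frac{\Theta x-\Theta y}r\Big)\Big).
\]
We have $|\Gamma|\lesssim\eps r^{-d}(1+|x-y|/r)^{-d-3}$. Since $\Theta$ preserves volume, $\int\Gamma\,dy=0$. This gives the first bound. If $\chi$ is even, then $\Gamma$ is symmetric, and for a test function $\psi'$,
\[
\int\psi\psi'=-\frac12\iint\Gamma(x,y)\big(\phi'(x)-\phi'(y)\big)\big(\psi'(x)-\psi'(y)\big)\,dx\,dy .
\]
This is $\lesssim\eps r\,\osc_r\phi\,\|\nabla\psi'\|_{L^1}$.
\end{proof}

\begin{lemma}\label{l:freq}
Let $\Theta$ be flat and $\mu\Lambda^{1/4}\le|k|\le\lambda$. Up to a uniform error $O(\lambda^{-100})$, the function $e_k\circ\Theta$ has frequencies in the ball $|k'-k|\le\Lambda^{-\theta}|k|$.
\end{lemma}

\begin{proof}
For $k'$ outside the ball, the phase $k\cdot\Theta(x)-k'\cdot x$ has gradient of size at least $\frac12|k-k'|$. Its derivatives of order $N+1$ are $\lesssim_N|k-k'|\mu^N$. Each integration by parts in the Fourier coefficient therefore gains a factor $\mu/|k-k'|\le\Lambda^{\theta-1/4}$. We integrate by parts sufficiently often and sum over $k'$.
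\end{proof}

\section{Homogenization}\label{s:hom}

\subsection{Notations of this section}

Fix $0<\kappa<\kappa_2^*$. Let $\rho$ solve \eqref{e:ad} with $f=0$ and $\|\rho_\ini\|\le1$. We shift time so that $s=0$, and shift slots and cells accordingly. Let $Q$ be the least index with $\kappa_Q^*\le\kappa$. Put $\kappa_Q=\kappa$, and define $\kappa_{q-1}=\kappa_q'$ by \eqref{e:eddy} at level $q$, for $q=Q,\dots,1$. By \eqref{e:Z2},
\[
\kappa_{q-1}\approx\kappa_q+\frac{\kappa^*_{q-1}}{1+\kappa_q\lambda_q^2\tau_q}\gtrsim\min\Big\{\kappa_{q-1}^*,\ \kappa_q+\frac{(\kappa_{q-1}^*/S_q)^2}{\kappa_q}\Big\}.
\]
Also $\kappa_{q-1}\le\kappa_q+C\kappa_{q-1}^*$, and $\kappa_q^*$ decreases faster than geometrically. Hence
\begin{equation}\label{e:kappaq}
\kappa_q^*/S_{q+1}\lesssim\kappa_q\lesssim\kappa_q^*\quad(q<Q),\qquad\kappa_Q^*\le\kappa_Q<\kappa^*_{Q-1}.
\end{equation}
So \eqref{e:window} holds at every level, whatever the value of $\kappa$. Let $D_q=(\kappa_{q-1}\tau_q)^{1/2}$, and define
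\[
\cA_q=1+\sup_t(t/\tau_q)^{1/2}\osc_{D_q}\rho(t)\quad(q\le Q),\qquad\cA_{Q+1}=1+\sup_t(\kappa t)^{1/2}\|\nabla\rho(t)\| .
\]
These numbers are finite by Lemma \ref{l:parabolic}. For $q<Q$ and $r\ge D_{q+1}$, put
\[
G_q(r)=\sup_t\,(\kappa_qt)^{1/2}\|\nabla\Pi_r\rho(t)\|\lesssim\cA_{q+1},
\]
where $t>0$ runs over the endpoints of the cells of level $q+1$.

\begin{definition}
Let $t_q^*=3T_{q+1}$ for $q<Q$, and $t_Q^*=\kappa$. A function $\varrho$, defined for $t\ge t_q^*$, is an \emph{approximation at level $q$ with error $e$} if
\begin{gather}
(\partial_t+u_q\cdot\nabla-\kappa_q\Delta)\varrho=\divr E,\qquad\|E(t)\|\le e\,(\kappa_q/t)^{1/2},\label{e:approx}\\
\|\varrho(t)-\rho(t)\|\le\delta_{q+1}\cA_{q+1}(\tau_q/t)^{1/2},\qquad\|\nabla\varrho(t)\|\lesssim\cA_{q+1}(\kappa_qt)^{-1/2},\label{e:close}
\end{gather}
and moreover $\|\varrho\|\lesssim1$ and $[\nabla\varrho(t)]_{C^{1/2}}\le\lambda_q^5$.
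\end{definition}

By Proposition \ref{p:euler}(a) and Lemma \ref{l:parabolic}, $\rho$ itself is an approximation at level $Q$ with error $\delta_{Q+1}\cA_{Q+1}$.

\subsection{Main results of this section}

Let $A$ be a constant, fixed in Section \ref{ss:grad}. For $q<Q$, let $(H_q)$ denote the following two statements.
\begin{enumerate}
\item[(H1)] For each $r$ with $1\le r/D_{q+1}\le\Lambda_{q+1}^{\theta/2}$, there is an approximation $\varrho_r$ at level $q$ with error
\[
C(D_{q+1}/r)^{2/3}G_q(r)+\tfrac12\delta_{q+1}\cA_{q+1}.
\]
It equals $\Pi_r\rho$ at the endpoints of the cells of level $q+1$.
\item[(H2)] For $r=D_{q+1}(\log\lambda_{q+1})^A$ we have $\cA_{q+1}\le CG_q(r)+L$.
\end{enumerate}
Let $(H_Q)$ be the empty statement. For the largest $r$ in (H1), the error is at most $\delta_{q+1}\cA_{q+1}$.

\begin{proposition}\label{p:grad}
Let $1\le q\le Q$. If $(H_q)$ holds, then $\cA_{q+1}\le L\cA_q$.
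\end{proposition}

\begin{proposition}\label{p:hom}
Let $2\le q\le Q$. If $(H_q)$ holds, then $(H_{q-1})$ holds.
\end{proposition}

In both proofs we use the notation of Section \ref{s:pulse} at level $q$. Thus $\kappa$ now stands for $\kappa_q$, and $\kappa'=\kappa_{q-1}$, $D=D_q$. Let $\varrho$ be an approximation with error $e$, and put $\tilde\varrho=\varrho\circ\Phi_j^{-1}$ on slot $j$ and on the last quarter of the preceding slot. By Proposition \ref{p:euler}(a),(c),
\begin{equation}\label{e:duhamel}
\tilde\varrho(t)=K_{t',t}\tilde\varrho(t')+\int_{t'}^tK_{t'',t}\divr\tilde E(t'')\,dt'',\qquad\|\tilde E(t)\|\lesssim(e+\eps\cA_{q+1})(\kappa/t)^{1/2}.
\end{equation}
Indeed, $\Phi_j$ preserves volume, and it changes the diffusion matrix by $O(\eps\kappa)$. The fields $\divr Z_q$ and $\tilde W_j-W_j$ have antisymmetric potentials of size $\lesssim\lambda^{-10}\le\eps\kappa$. All these contributions are in divergence form.

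\subsection{Proof of Proposition \ref{p:grad}}\label{ss:grad}

If $q<Q$, let $\varrho=\varrho_r$ with $r$ as in (H2). If $q=Q$, let $\varrho=\rho$. Take $t\ge2t_q^*$, and use \eqref{e:duhamel} with $t-t'=h=\min\{t/2,\tau/4\}$.

If $h=t/2$, we bound the first term by \eqref{e:S1} and $\|\varrho\|\lesssim1$. Otherwise we use the weight in \eqref{e:S1}, together with $\osc_D\tilde\varrho(t')\lesssim(\cA_q+\delta_{q+1}\cA_{q+1})(\tau/t)^{1/2}$. In both cases,
\[
\|\nabla K_{t',t}\tilde\varrho(t')\|\le L(\cA_q+\delta_{q+1}\cA_{q+1})(\kappa t)^{-1/2}.
\]
By \eqref{e:S1} and the semigroup property, the operators $K_{t-p,t}\divr$ and $\nabla K_{t-p,t}\divr$ have norms at most $L(\kappa p)^{-1/2}$ and $L(\kappa p)^{-1}$ on $L^\infty$. So an increment of length $l=\lambda^{-10}$ of the integral in \eqref{e:duhamel} is at most
\[
L\sup_{[t',t]}\|\tilde E\|\int_0^h\min\Big\{\frac l{\kappa p},\frac1{(\kappa p)^{1/2}}\Big\}\,dp\le\frac{Ll}{\kappa}\sup_{[t',t]}\|\tilde E\| .
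\]
Difference quotients at scale $l$ differ from $\nabla\tilde\varrho$ by $\lesssim l^{1/2}\lambda^5=1$. Since $\eps\le\delta_{q+1}$, we conclude that
\[
(\kappa t)^{1/2}\|\nabla\varrho(t)\|\le L_0\,(\cA_q+e+\delta_{q+1}\cA_{q+1}),\qquad L_0=C(\log\lambda)^{C_0},
\]
where $C_0$ does not depend on $A$.

For $q=Q$ and $t\le2t^*_Q$, the left side is bounded by Lemma \ref{l:parabolic}. So $\cA_{Q+1}\le L(\cA_Q+\delta_{Q+1}\cA_{Q+1})$, and we absorb the last term.

For $q<Q$, the times $t\le2t_q^*$ contribute $\lesssim D_{q+1}/r\le1$ to $G_q(r)$. Hence
\[
G_q(r)\lesssim L_0\big(\cA_q+(\log\lambda)^{-2A/3}G_q(r)+\delta_{q+1}\cA_{q+1}\big).
\]
Fix $A=2C_0+2$ and absorb $G_q(r)$. Then use (H2) and absorb $\cA_{q+1}$. \qed

\subsection{Proof of Proposition \ref{p:hom}}

Let $\varrho$ be the approximation with the largest $r$ in (H1), or $\varrho=\rho$ if $q=Q$. By Proposition \ref{p:grad}, its error is at most $\fe\cA_q$, where $\fe$ denotes $L\delta_{q+1}$. The exponents were chosen so that
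\begin{equation}\label{e:small}
L\Lambda^{-\theta}+L\Lambda^{-1/24}\le\delta_{q+1},\qquad\fe\le\tfrac12\delta_q .
\end{equation}
Let $1\le r/D\le\Lambda^{\theta/2}$. Since $D$ is much larger than $\Lambda_{q+1}^{\theta/2}D_{q+1}$, we have $\Pi_r\varrho=\Pi_r\rho$ at the endpoints of slots.

Let $t_0\ge2T$ be the beginning of a cell, and number the slots from $t_0$, starting with $0$. We consider times in $[t_0-\tau,3t_0]$, and put $\Omega=\cA_q(\tau/t_0)^{1/2}$. At these times,
\[
\osc_D\varrho\lesssim\Omega,\qquad\|\varrho-\rho\|\le\fe\Omega,\qquad\|\nabla\varrho\|\le L\Omega/\sigma,\qquad\|\tilde E\|\le\fe\sigma\Omega/\tau .
\]
Let $\phi_j$ and $\phi_j^+$ be the values of $\varrho\circ\Phi_j^{-1}$ at the beginning and at the end of slot $j$. Then $\phi_{j+1}=\phi_j^+\circ\Theta_j$, where $\Theta_j=\Phi_j\circ\Phi_{j+1}^{-1}$ is flat.

\Step{1}{One slot}
We claim that
\begin{equation}\label{e:slot}
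\|\phi_j^+-K_j\phi_j\|\le\fe\Omega,\qquad\|\Pi_r(\phi_j^+-K_j\phi_j)\|_{-1}\le\fe D\Omega .
\end{equation}
The first bound follows from \eqref{e:duhamel} and \eqref{e:S1}. It also holds over any part of the slot.

For the second bound, take a test function $\psi$, and put $\psi_r=\Pi_r\psi$. We have
\[
|\psi_r(z)-\psi_r(z')|\lesssim|z-z'|\,(1+|z-z'|/r)^{d+1}\,\psi^\sharp(z'),\qquad\psi^\sharp=|\nabla\psi|*r^{-d}(1+|\cdot|/r)^{-d-1}.
\]
The adjoint of $K_{t-p,t}$ preserves constants. So \eqref{e:S1} gives
\[
\|\nabla K_{t-p,t}^*\psi_r\|_{L^1}\le LD(\kappa p)^{-1/2}\|\nabla\psi\|_{L^1}.
\]
Pairing with $\tilde E$ and integrating over $0<p<\tau$ proves the claim.

\Step{2}{The preceding pulse removes the corrector}
Let $l=\ell\Lambda^{1/24}$ and $l'\in\{l,2l\}$. By \eqref{e:scales}, $\ell\ll l\ll D$. Decompose
\[
1-\Pi_{l'}=\sum_{p\ge0}(\chi_p+\chi_p').
\]
Here $\chi_p$ and $\chi_p'$ are smooth multipliers supported where $|k|\approx2^p/l$, in the cones $|k_n|\ge|k|/2$ and $|k_\tg|\ge|k|/2$ of slot $j$, respectively.

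The direction $\mathbf e_n$ is tangential for slot $j-1$. So \eqref{e:S2} gives
\[
\|\chi_pK_{j-1}\phi_{j-1}\|\le L2^{-p}\Lambda^{-1/24}\Omega .
\]
By \eqref{e:slot} and Lemma \ref{l:comm}, it follows that $\|\chi_p\phi_j\|\le\fe\Omega$. We use this for the $O(\log\lambda)$ indices with $2^p/l\le\lambda^3$. For the others we use the bound on $\nabla\varrho$. Thus
\begin{equation}\label{e:cone}
\sum_p\|\chi_p\phi_j\|\le\fe\Omega .
\end{equation}
Next, $\chi_p'\phi_j$ is the tangential divergence of a field of size $\lesssim2^{-p}l\,\Omega$. Tangential derivatives commute with $K_j$ and $\bar K_j$. By \eqref{e:S2} and \eqref{e:cone},
\begin{equation}\label{e:forget}
\|K_j(1-\Pi_{l'})\phi_j\|+\|\bar K_j(1-\Pi_{l'})\phi_j\|\le\fe\Omega .
\end{equation}

\Step{3}{The flux over a cell}
Let $\chi^\tg$ be the analogue of $\Pi_{r/2}$ in the tangential variables. Let $\chi^n$ be the analogue of $\Pi_{8\ell}$ in the normal variable. Since $K_j$ preserves tangential frequencies, $\Pi_rK_j\phi_j=\Pi_rK_j\chi^\tg\phi_j$. By Lemma \ref{l:step}(c),
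\[
\Pi_rK_j\chi^\tg\chi^n\phi_j=\bar K_j\Pi_r\phi_j .
\]
The remaining part $\phi'=\chi^\tg(1-\chi^n)\phi_j$ has frequencies on which $\sum_p\chi_p=1$. So $\|\phi'\|\le\fe\Omega$ by \eqref{e:cone}. Also $\Pi_r\phi'=0$, so Lemma \ref{l:step}(a) gives
\[
\|\Pi_rK_j\phi'\|_{-1}=\|\Pi_r(K_j-1)\phi'\|_{-1}\le\fe D\Omega .
\]
Together with \eqref{e:slot}, this yields
\begin{equation}\label{e:oneflux}
\|\Pi_r\phi_j^+-\bar K_j\Pi_r\phi_j\|_{-1}\le\fe D\Omega .
\end{equation}

We now pass to one frame for the whole cell. Let $X_j$ be the flow of $v_q$ from $t_0$ to $t_0+j\tau$, and put $f_j=\varrho(t_0+j\tau)\circ X_j$. With $\Psi=\Phi_j(t_0)$ we have $f_j=\phi_j\circ\Psi$ and $f_{j+1}=\phi_j^+\circ\Psi$. Composition with $\Psi$ is bounded in $\|\cdot\|_{-1}$. By Lemma \ref{l:comm} and \eqref{e:small}, commuting it with $\Pi_r$ costs $\lesssim\eps(r/D)^2D\Omega\le\fe D\Omega$.

To commute it with $\bar K_j$, let $\omega$ be the step of $\bar K_j$, and let $h=\Pi_r\phi_j$. Since $\E\omega=0$,
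\[
(\bar K_j-1)h=\divr\int_0^1(1-p)\,\E\big[\omega\,(\omega\cdot\nabla h)(\cdot+p\omega)\big]\,dp .
\]
For any field $F$ we have $(\divr F)\circ\Psi=\divr(\Psi^*F)$. Comparing the fluxes for $h$ and for $h\circ\Psi$ gives
\[
\|(\bar K_jh)\circ\Psi-\bar K_j(h\circ\Psi)\|_{-1}\lesssim\eps D^2\|\nabla h\|+\eps D^3\|\nabla^2h\|\lesssim\eps D\Omega .
\]
Hence \eqref{e:oneflux} becomes $\|\Pi_rf_{j+1}-\bar K_j\Pi_rf_j\|_{-1}\le\fe D\Omega$. We iterate this over the $2d$ slots, using that $\bar K_j$ is a contraction in $\|\cdot\|_{-1}$.

By Proposition \ref{p:euler}(b), $X_{2d}$ is also the flow of $u_{q-1}$ across the cell. Put
\[
h_0=\Pi_r\rho(t_0),\qquad h_1=\big(\Pi_r\rho(t_0+T)\big)\circ X_{2d}.
\]
By Lemma \ref{l:step}(b) and Taylor's formula, $\bar K_{2d-1}\cdots\bar K_0h_0$ differs from $h_0+\kappa'T\Delta h_0$ by $\lesssim D^3\|\nabla^2h_0\|$ in $\|\cdot\|_{-1}$. One more use of Lemma \ref{l:comm}, and Bernstein's inequality, give
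\begin{equation}\label{e:cell}
h_1-h_0=\divr(\kappa'T\nabla h_0+F),\qquad\|F\|\le\kappa'T\Big(C\frac Dr\,G+\fe\cA_q\Big)(\kappa't_0)^{-1/2},
\end{equation}
where $G=G_{q-1}(r)$.

\Step{4}{Proof of \textup{(H1)}}
Let $X_t$ be the flow of $u_{q-1}$ from $t_0$. Define $\varrho_r$ in the cell by
\[
\varrho_r(t)\circ X_t=h_0+\frac{t-t_0}T\,(h_1-h_0).
\]
These pieces fit together continuously. The bounds on $\varrho_r$ and on its spatial derivatives follow from Bernstein's inequality and $G\lesssim\cA_q$. By \eqref{e:cell} and the flatness of $X_t$, equation \eqref{e:approx} holds at level $q-1$ with
\[
\|E\|\lesssim\|F\|/T+\kappa'\eps\big(\|\nabla h_0\|+\|\nabla h_1\|\big)+\kappa'\|\nabla(h_1-h_0)\| .
\]
For every $p>0$ we have $\|\nabla\phi\|\lesssim p^{-2}\|\phi\|_{-1}+p\|\nabla^2\phi\|$. Take $\phi=h_1-h_0$ and $p^3=D^2r$. Since $\|\nabla^2\phi\|\lesssim G(\kappa't_0)^{-1/2}/r$, we obtain
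\[
\|\nabla(h_1-h_0)\|\lesssim(D/r)^{2/3}(G+\fe\cA_q)(\kappa't_0)^{-1/2}.
\]
By \eqref{e:small}, the error has the size required in (H1).

It remains to prove the first bound in \eqref{e:close}. By Lemma \ref{l:step}(a) and \eqref{e:slot}, $\rho$ varies by $\lesssim\Omega$ along trajectories of $v_q$ within the cell. These trajectories stay within $CU\tau\lesssim S^{1/2}D$ of those of $u_{q-1}$. Also $\|\Pi_r\rho-\rho\|\lesssim(r/D)\Omega$. Therefore $\|\varrho_r-\rho\|\lesssim S^{1/2}\Omega$. By \eqref{e:rel}, this is at most $\delta_q\cA_q(\tau_{q-1}/t)^{1/2}$.

\Step{5}{Proof of \textup{(H2)}}
Now let $r=D(\log\lambda)^A$ and $N=\lceil(r/D)^2\log^2\lambda\rceil$. Times $t\le3NT$ contribute at most $L$ to $\cA_q$. For larger $t$, choose $t_0$ with $NT\le t-t_0\le(N+1)T$.

Put $p_j=\Pi_l\phi_j$. Lemma \ref{l:step}(c) gives $\Pi_lK_j\Pi_{2l}=\bar K_j\Pi_{2l}$. So, by \eqref{e:forget}, the functions
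\[
\Pi_lK_j\phi_j,\qquad\bar K_j\Pi_{2l}\phi_j,\qquad\bar K_j\phi_j,\qquad\bar K_jp_j
\]
differ from one another by at most $\fe\Omega$. With \eqref{e:slot} and Lemma \ref{l:comm}, this gives
\[
p_{j+1}=(\bar K_jp_j)\circ\Theta_j+O(\fe\Omega),\qquad\phi_{j+1}=(K_jp_j)\circ\Theta_j+O(\fe\Omega).
\]
Let $t$ lie in slot $J+1$. Let $\mathcal T$ be the composition of the Markov operators $\phi\mapsto(\bar K_j\phi)\circ\Theta_j$ for $0\le j<J$. Then $p_J=\mathcal Tp_0+O(N\fe\Omega)$. By Lemma \ref{l:step}(a),
\begin{equation}\label{e:oscT}
\osc_D\rho(t)\lesssim\osc_D\mathcal Tp_0+N\fe\Omega .
\end{equation}

We split $p_0$ at frequency $1/r$. By Lemma \ref{l:comm}, $\Pi_rp_0=(\Pi_r\rho(t_0))\circ\Phi_0(t_0)^{-1}+O(\fe\Omega)$. The operator $\mathcal T$ increases Lipschitz constants by at most $(1+C\eps)^J\lesssim1$. Hence
\[
\osc_D\mathcal T\Pi_rp_0\lesssim G\,(\tau/t)^{1/2}+\fe\Omega .
\]

The function $(1-\Pi_r)p_0$ is a combination, with bounded coefficients, of at most $\lambda^d$ modes $e_k$ with $1/r\le|k|\le2/l$. Since $r\le LS\ell$ and $\varsigma<2/3$, Lemma \ref{l:freq} applies to these frequencies. Up to an error $O(\lambda^{-90})$, each $e_k$ therefore keeps its frequencies in the ball $|k'-k|\le|k|/10$ during all $J$ steps. For one of any two consecutive slots, $|k'_\tg|\ge|k|/2$ on this ball. By Lemma \ref{l:step}(b), such a step multiplies the $L^2$ norm by at most $1-c(D/r)^2$. The other steps do not increase it. By the choice of $N$ and Bernstein's inequality, $\|\mathcal Te_k\|\lesssim\lambda^{-80}$.

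Inserting both bounds in \eqref{e:oscT} gives $\cA_q\le CG+L+CN\fe\cA_q$. Since $N\le L$, the last term can be absorbed. This proves (H2). \qed

\section{Proof of the main results}\label{s:proof}

From now on $\lambda_*$ is fixed, and constants may depend on $u$.

\subsection{Proof of Theorem \ref{t:main}(i)}

We first show that
\begin{equation}\label{e:key}
\|P_{s,t}\phi\|_{C^{\alpha_1}}\lesssim(t-s)^{-1/2}\|\phi\| .
\end{equation}
For $\kappa\ge\kappa_2^*$ this follows from Lemma \ref{l:parabolic}. Otherwise we use the notation of Section \ref{s:hom}. By Propositions \ref{p:grad} and \ref{p:hom} and downward induction, $(H_q)$ and $\cA_{q+1}\le L\cA_q$ hold for $1\le q\le Q$. Since $\cA_1\lesssim1$ and $\log\lambda_q\approx b^q$,
\begin{equation}\label{e:Aq}
\cA_q\le Ce^{Cq^2}\lesssim_\epsilon\lambda_q^\epsilon\qquad\text{for every }\epsilon>0\text{ and }q\le Q+1,
\end{equation}
uniformly in $\kappa$.

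Let $\lambda_{q+1}^{-1}\le r\le\lambda_q^{-1}$ with $1\le q\le Q$. Then $r\le D_q$, and so
\[
t^{1/2}\osc_r\rho(t)\le\cA_q\tau_q^{1/2}\lesssim\lambda_q^{-\frac{1-\gamma}2+\iota}\lesssim r^{\alpha_1}
\]
for small $\iota$, by \eqref{e:alpha1}. Let $r\le\lambda_{Q+1}^{-1}$. Since $\kappa\ge\kappa_Q^*\ge\lambda_{Q+1}^{-1-\gamma}$,
\[
t^{1/2}\osc_r\rho(t)\le r\,\cA_{Q+1}\lambda_{Q+1}^{(1+\gamma)/2}\lesssim r^{\alpha_1}.
\]
For $r\ge\lambda_1^{-1}$ we use the maximum principle. This proves \eqref{e:key}, and with it the first bound in \eqref{e:reg}.

For the second bound, interpolation gives $\|P_{s,t}\phi\|_{C^\alpha}\lesssim(t-s)^{-\alpha/(2\alpha_1)}\|\phi\|$. Let $\phi$ be the Littlewood--Paley piece of $\rho_\ini$ at scale $r$. Put $h=r^{1-\gamma}$ and $\alpha''=\alpha(1-\gamma)/(2\alpha_1)$. If $t-s\ge h$, then $\|P_{s,t}\phi\|_{C^\alpha}\lesssim r^{-\alpha''}\|\phi\|$.

If $t-s\le h$, let $\psi$ solve \eqref{e:ad} with datum $\phi$ and drift $\Pi_ru$. Since $\|\nabla\Pi_ru\|\lesssim1/h$, we have $\|\nabla\psi\|\lesssim\|\phi\|/r$. Also $\|u-\Pi_ru\|\lesssim r^\gamma$. Duhamel's formula gives
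\[
\|P_{s,t}\phi\|_{C^\alpha}\lesssim r^{-\alpha}\|\phi\|+r^{\gamma-1}\|\phi\|\int_0^hp^{-\alpha/(2\alpha_1)}\,dp\lesssim r^{-\alpha''}\|\phi\| .
\]
Since $\alpha''<\alpha'$, we can sum over dyadic $r$. \qed

\subsection{Proof of Theorem \ref{t:main}(ii) and (iii)}

It suffices to prove both statements with $\alpha_1$ in place of $\alpha$. Let $\sX$ be the backward stochastic trajectory from $(x,t)$, and write $\E_x$ for its expectation. By \eqref{e:key}, the laws of $\sX_{t-h}$ started from $x$ and from $x'$ have a common part of mass at least $\frac12$ whenever
\begin{equation}\label{e:rh}
|x-x'|\le r_h:=c\,h^{1/(2\alpha_1)}.
\end{equation}
Hence, for such points, any function $Y$ of $\sX_{t-h}$ and any constants $m,m'$ satisfy
\begin{equation}\label{e:overlap}
|m-m'|\le2\,\E_x|Y-m|+2\,\E_{x'}|Y-m'| .
\end{equation}

For (ii), we may assume that $\rho_\ini$ is bounded. Take $h=t-s$ and $Y=\rho_\ini(\sX_s)$. The mean of $Y$ is $\rho_\kappa(x,t)$. Its variance $V(x)$ satisfies the fluctuation--dissipation relation of \cite{DE},
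\[
\int V\,dx=\|\rho_\ini\|_{L^2}^2-\|\rho_\kappa(t)\|_{L^2}^2=2\kappa\int_s^t\|\nabla\rho_\kappa\|^2_{L^2}\,dt' .
\]
By \eqref{e:overlap}, $|\rho_\kappa(x,t)-\rho_\kappa(x',t)|^2\lesssim V(x)+V(x')$ under \eqref{e:rh}. Since $\rho_\kappa(t)$ has zero mean,
\[
\|\rho_\kappa(t)\|_{L^2}^2\lesssim r_h^{-2}\sup_{|z|\le r_h}\|\rho_\kappa(\cdot+z,t)-\rho_\kappa(\cdot,t)\|_{L^2}^2\lesssim h^{-1/\alpha_1}\int V\,dx .
\]
Adding $\int V\,dx$ to both sides proves (ii).

For (iii) we use a Nash-type argument. Let $\phi$ be bounded with $\|\phi\|_{L^1}=1$, and put $m=\sup_t(t-s)^{d/(2\alpha_1)}\|P_{s,t}\phi\|$. We use the interpolation inequality
\[
\|\psi\|^{d+\alpha_1}\lesssim\|\psi\|_{L^1}^{\alpha_1}\|\psi\|^d_{C^{\alpha_1}}
\]
for $\psi=P_{s,t}\phi$, and apply \eqref{e:key} on the second half of $[s,t]$. This gives $m^{d+\alpha_1}\lesssim m^d$, so $m\lesssim1$. Since $u$ is divergence-free, $P_{s,t}$ is also the evolution of the law of $\sX$. This proves the density bound. It implies that each ball of radius $c(t-s)^{1/(2\alpha_1)}$ has probability at most $\frac12$, which gives the bound on the separation. \qed

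\subsection{Proof of Theorem \ref{t:limit}}

\Step{1}{Convergence}
First let $f=0$, $\|\rho_\ini\|\le1$ and $s=0$. Fix a large $q$, and let $\kappa$ be so small that $Q\ge q+2$. By \eqref{e:kappaq} and \eqref{e:rel}, the parameter $\sfs$ at level $q+1$ is $\preceq\Lambda_{q+1}^{-2\theta}$. So \eqref{e:eddy} and \eqref{e:Z2} give
\[
\kappa_q=\kappa_q^\circ\,(1+O(\delta_{q+1})),
\]
where $\kappa_q^\circ\approx\kappa_q^*$ does not depend on $\kappa$. Let $\varrho$ be the approximation at level $q$ with the largest $r$ in (H1). Then \eqref{e:approx} holds with $\kappa_q^\circ$ in place of $\kappa_q$, and with $e\lesssim\delta_{q+1}\cA_{q+1}$.

Let $\rho_q^\circ$ solve $(\partial_t+u_q\cdot\nabla-\kappa_q^\circ\Delta)\rho_q^\circ=0$ for $t\ge\tau_q$, with $\rho_q^\circ(\tau_q)=\rho_\ini$. The energy estimate for $\varrho-\rho_q^\circ$, together with \eqref{e:close}, gives for $t\ge\tau_q$
\[
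\|\rho_\kappa(t)-\rho_q^\circ(t)\|_{L^2}\lesssim\|\rho_\kappa(\tau_q)-\rho_\ini\|+\delta_{q+1}\cA_{q+1}\,|\log\tau_q|^{1/2}.
\]
The right side tends to zero as $q\to\infty$, uniformly in $\kappa$. For the first term this follows from the continuity of $\rho_\ini$, since trajectories move by $O(h^{1/2})$ in time $h$. For the second it follows from \eqref{e:Aq}. As $\rho_q^\circ$ does not depend on $\kappa$, the family $\rho_\kappa(t)$ is Cauchy in $L^2$ as $\kappa\to0$.

By \eqref{e:key} and the same bound on displacements, the family is equicontinuous in $(x,t)$. So it converges uniformly. The same proof applies from any initial time, and Duhamel's formula then covers $f\ne0$.

\Step{2}{The dissipation measure}
The local energy identity is
\[
\kappa|\nabla\rho_\kappa|^2=f\rho_\kappa-\tfrac12(\partial_t+u\cdot\nabla-\kappa\Delta)\rho_\kappa^2 .
\]
It shows that $\kappa|\nabla\rho_\kappa|^2$ has bounded mass and converges weakly to
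\[
\mathcal D=f\rho-\tfrac12(\partial_t+u\cdot\nabla)\rho^2 .
\]
Suppose that $\nabla_x\rho=0$ on an open cylinder. There $\rho$ depends only on $t$, and the limit equation reads $\partial_t\rho=f$. So $\mathcal D=0$ on the cylinder, and $f$ is constant on its base. Thus $\supp\mathcal D\subset\supp\nabla_x\rho$, and $\nabla_x\rho$ has full support if $f$ is not constant on any ball.

Conversely, suppose that $\mathcal D=0$ near $(x_0,t)$. Take a small ball $B$ around $x_0$, and any sufficiently small $h$. For $x\in B$, the random variable
\[
\rho_\kappa(\sX_{t-h},t-h)+\int_{t-h}^tf(\sX_{t'})\,dt'
\]
has mean $\rho_\kappa(x,t)$ and variance $V_\kappa(x)=2\kappa\,\E_x\int_{t-h}^t|\nabla\rho_\kappa|^2(\sX_{t'},t')\,dt'$. Hence
\[
\int_BV_\kappa\,dx=2\int_{t-h}^t\!\int\kappa|\nabla\rho_\kappa|^2\,P_{t',t}^*\mathbf 1_B\,dx\,dt' .
\]
The function $P_{t',t}^*\mathbf 1_B$ is at most $1$. As $\kappa\to0$, it tends to zero uniformly outside the $Ch$-neighbourhood of $B$. So $\int_BV_\kappa\to0$, and $V_\kappa\to0$ almost everywhere in $B$ along a subsequence.

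Since $f$ is Lipschitz, $\int_{t-h}^tf(\sX_{t'})\,dt'$ differs from $hf(x)$ by $\lesssim h^2+h(\kappa h)^{1/2}$ in mean. Apply \eqref{e:overlap} with $Y=\rho_\kappa(\sX_{t-h},t-h)$, $m=\rho_\kappa(x,t)-hf(x)$ and the corresponding $m'$, and let $\kappa\to0$. Since $r_h\le h$ and $\rho$ is continuous, we get
\[
|\rho(x,t)-\rho(x',t)|\lesssim h^2\approx r_h^{4\alpha_1}\qquad\text{for }x,x'\in B,\ |x-x'|\le r_h .
\]
We have $4\alpha_1>1$, and $h$ can be arbitrarily small. So $\rho(\cdot,t)$ is constant on $B$. This proves $\supp\nabla_x\rho\subset\supp\mathcal D$.

The last assertion of the theorem follows from $\liminf_{\kappa\to0}\kappa\iint_{\mathcal U}|\nabla\rho_\kappa|^2\ge\mathcal D(\mathcal U)$. \qed

\section{Appendix}

We record two standard facts. The first combines Proposition 2.1.4 and Lemma 2.3.1 of \cite{Nualart}.

\begin{lemma}[Integration by parts on Wiener space]\label{l:malliavin}
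Let $F$ and $Y$ be $\R^m$-valued random variables in the Malliavin class $\mathbb D^\infty$. Suppose that the Malliavin matrix $M$ of $F$ satisfies
\[
\sup_{|\xi|=1}\operatorname{Prob}(\xi\cdot M\xi\le\epsilon)\le C_N\epsilon^N\qquad\text{for all }N\ge1\text{ and }\epsilon>0 .
\]
Then $|\E\,Y\cdot\nabla\phi(F)|\le C(\E\,\phi(F)^2)^{1/2}$ for all $\phi\in C_b^\infty$. The constant depends only on finitely many of the $C_N$ and of the Malliavin--Sobolev norms of $F$ and $Y$.
\end{lemma}

The second is the interior $C^{1,1/2}$ estimate for the heat equation with a bounded drift, rescaled by $x\mapsto\kappa x$ and $t\mapsto\kappa t$.

\begin{lemma}[Parabolic estimates]\label{l:parabolic}
Let $\rho$ solve \eqref{e:ad} with $f=0$, $s=0$ and $\|\rho_\ini\|\le1$. Then
\[
\|\nabla\rho(t)\|\le C\big(\kappa\min\{t,\kappa\}\big)^{-1/2}\quad(t>0),\qquad[\nabla\rho(t)]_{C^{1/2}}\le C\kappa^{-3/2}\quad(t\ge\kappa),
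\]
where $C$ depends only on $d$ and $\|u\|$.
\end{lemma}

\end{document}
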